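# Hsiang–Pati coordinates on algebraic varieties of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic variety in characteristic zero has a projective resolution, which is an isomorphism over the smooth locus, on which the pulled-back cotangent sheaf is generated by differential monomials. This settles the Hsiang–Pati conjecture for algebraic varieties. It was previously known in dimension at most three.

## 1. Introduction

Let $X$ be a variety of dimension $n$. Let $\sigma:W\to X$ be a resolution that is an isomorphism over the smooth locus, such that $E=\sigma^{-1}(\operatorname{Sing}X)$ is a simple normal crossings (snc) divisor. The *logarithmic Fitting ideal* $\mathcal F_i(\sigma)$, for $0\le i<n$, is generated by the minors of order $n-i$ of the map
$$\sigma^*\Omega_X\to\Omega_W(\log E).$$

The Hsiang–Pati conjecture, in a form due to Youssin, is [BBGM, Conjecture 1.1]. It asks for a $\sigma$ such that the image of this map is locally generated by differential monomials
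$$d(u^{\alpha_1}),\dots,d(u^{\alpha_s}),\qquad d(u^{\beta_1}v_1),\dots,d(u^{\beta_{n-s}}v_{n-s}).$$
Here $(u,v)$ are étale coordinates, $E=\{u_1\cdots u_s=0\}$, the $\alpha_i$ are linearly independent, and the set of all exponents is totally ordered. By [BBGM, Theorem 1.2], this holds if and only if every $\mathcal F_i(\sigma)$ is locally generated by a monomial in the components of $E$. The conjecture comes from the study of $L^2$-cohomology. Its difficulty is that the $\mathcal F_i$ do not commute with blowing up.

**Previous results.**

- Hsiang and Pati [HP] and Pardon and Stern [PS] treated surfaces with isolated singularities.
- Belotto da Silva, Bierstone, Grandjean and Milman [BBGM] proved the conjecture for $n\le3$. In arbitrary dimension they monomialized the two extreme ideals $\mathcal F_0$ and $\mathcal F_{n-1}$.
- Jiang [Ji] recently monomialized $\mathcal F_{n-1}$ and $\mathcal F_{n-2}$ by *local* blow-ups, for log-rank adapted morphisms in any dimension.

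Toroidalization theorems such as [ADK] also modify the target, so they do not control $\sigma^*\Omega_X$.

**New results.** We monomialize all the ideals $\mathcal F_i$, globally and in every dimension.

**Theorem 1.1.** *Let $X$ be a reduced separated scheme of finite type and pure dimension $n$ over a field $k$ of characteristic zero. Let $I\subseteq\mathcal O_X$ be an ideal with nowhere dense zero set, and put $\Sigma=\operatorname{Sing}X\cup V(I)$. There is a projective birational morphism $\sigma:W\to X$ with the following properties.*

1. *$W$ is smooth, $\sigma$ is an isomorphism over $X\setminus\Sigma$, the set $E=\sigma^{-1}(\Sigma)$ is an snc divisor, and $I\mathcal O_W$ is invertible.*
2. *There are divisors $D_1\ge\dots\ge D_n\ge0$ supported on $E$ such that, locally, $\Omega_W(\log E)$ has a basis $\omega_1,\dots,\omega_n$ for which $b_1\omega_1,\dots,b_n\omega_n$ is a basis of the image of $\sigma^*\Omega_X$. Here $b_j$ is an equation of $D_j$.*

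*In particular $\mathcal F_i(\sigma)=\mathcal O_W(-D_{i+1}-\dots-D_n)$ for all $i$.*

Taking $I=\mathcal O_X$ gives the following.

**Corollary 1.2.** *The Hsiang–Pati conjecture holds for algebraic varieties of every dimension in characteristic zero.*

For a complex projective variety, it follows that the Fubini–Study metric pulls back to a metric locally quasi-isometric to $\sum|d(u^{\alpha_i})|^2+\sum|d(u^{\beta_j}v_j)|^2$. Section 7 extends the theorem to arbitrary morphisms and to isolated complex analytic singularities.

The conjecture is also posed for general analytic spaces, which we do not treat. Nor do we prove the stronger variant, obtained in [BBGM] for $n\le3$, in which $\sigma$ is a composite of blow-ups with smooth centers.

**Method and credit.** Our construction resembles Temkin's treatment [T2] of the canonical centers of [ATW] and [McQ]. There one looks for a maximal admissible center. It is reached by enlarging an ideal with coefficient ideals, in a way that does not disturb the center, and it is recorded as a $\mathbb Q$-ideal.

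We work along arcs, with balls in place of weighted centers. We construct a flag $X=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_n$. A coefficient ideal of the Chow form of $Z_j$ computes the radius $w_j$ of the largest open ball about an arc that misses $Z_j$, suitably truncated. These ideals together define a norm on tangent spaces. We choose $Z_j$ so that adding its ideals makes the $j$-th singular value of this norm equal to $1/w_j$ without disturbing the earlier ones. The $D_j$ then come from the roundings, in the sense of [T2], of the $\mathbb Q$-ideals $w_j$.

Proposition 3.2 is an infinitesimal relative of the stratification theorems of Mostowski [Mo], Parusiński [Pa] and Halupczok [Ha]. Its proof uses Jung's method and the idea of regular projections. The final duality argument is familiar from work on the Lipman–Zariski conjecture [SS].

**Conventions.** Until the end of Section 6, $k$ is algebraically closed. Let $K=\bigcup_m k((u^{1/m}))$, with its $u$-adic absolute value and valuation ring $O$. Vectors carry the maximum norm. The Gauss norm of a polynomial is the largest absolute value of a coefficient. Subvarieties are defined over $k$. We put
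$$\operatorname{dist}(p,S)=\inf_{q\in S(K)}|p-q|.$$
For a vector $\xi$ based at $p$, we write $\xi g=dg_p(\xi)$.

## 2. Chow forms and balls

Let $S\subseteq\mathbb A^N$ be closed, reduced and of pure dimension $d$. Let $\bar S$ be its closure in $\mathbb P^N$, with coordinates $(z_0:z)$. For a $(d+1)\times N$ matrix $\lambda$ and $y\in\mathbb A^{d+1}$, let $R(\lambda,y)$ be the Chow form of $\bar S$ evaluated on the $d+1$ linear forms $\lambda z-yz_0$; see [GKZ, Chapter 3]. It vanishes exactly when these forms have a common zero on $\bar S$, and
$$R(h\lambda,hy)=\det(h)^{\deg S}R(\lambda,y)\qquad(h\in GL_{d+1}).\tag{2.1}$$
For $S=\emptyset$ put $R=1$.

Expand $R(\lambda,\lambda x+y)$ in monomials in $(\lambda,y)$. Let $\Gamma_a(S)\subset k[x]$ be the finite set of coefficients of the monomials of degree $a$ in $y$. Put
$$c_a(p)=\max_{g\in\Gamma_a(S)}|g(p)|.$$
For every $p$, the polynomial $R(\lambda,\lambda p+y)$ is nonzero. Hence $\bigcup_a\Gamma_a(S)$ generates the unit ideal. The operator $\partial_{x_i}$ acts on $R(\lambda,\lambda x+y)$ as $\sum_l\lambda_{li}\partial_{y_l}$. Therefore
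$$|\xi g|\le|\xi|\,c_{a+1}(p)\qquad(g\in\Gamma_a(S)).\tag{2.2}$$

**Lemma 2.1.** *Suppose $S\ne\emptyset$. There is a finite set $\Pi$ of $k$-linear maps $\mathbb A^N\to\mathbb A^d$, each finite on $S$, with the following property. For every closed ball $\mathbb B$, of center $p\in K^N$ and radius $r\in|K^\times|$, these conditions are equivalent:*

*(a) $S(K)\cap\mathbb B\ne\emptyset$;*

*(b) $\max_{a\ge1}c_a(p)r^a\ge c_0(p)$;*

*(c) $\pi(S(K)\cap\mathbb B)=\pi(\mathbb B)$ for some $\pi\in\Pi$.*

*Proof.* The linear maps $\pi$ with no zero on $\bar S\cap\{z_0=0\}$ form a dense open set, and they are finite on $S$. Choose a finite subset $\Pi$ of this set on which no nonzero polynomial of degree at most $\deg R$ vanishes identically.

Choose $\varpi$ with $|\varpi|=r$. Let $Q(\lambda,y)$ be $R(\lambda,\lambda p+\varpi y)$, rescaled to have Gauss norm $1$. Let $\bar Q\ne0$ be its reduction over $k$. Condition (b) says that $\bar Q$ depends on $y$.

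(a)⇒(b). If $p+\varpi v\in S(K)$ with $v\in O^N$, then $\bar Q(\lambda,\lambda\bar v)=0$ identically in $\lambda$. So $\bar Q$ depends on $y$.

(b)⇒(c). Let $m\ge1$ be the degree of $\bar Q$ in $y$. Its part of degree $m$ satisfies (2.1). Hence the coefficient $e(\lambda)$ of $y_{d+1}^m$ is a nonzero polynomial, of degree at most $\deg R$. Write $\lambda=(\pi,\ell)$, where $\ell$ is the last row. Choose $\pi\in\Pi$ with $e(\pi,\cdot)\ne0$.

Let $y'\in O^d$. The fibre of $S(K)$ over $\pi p+\varpi y'$ is finite. Choose a $k$-linear form $\ell$ with $e(\pi,\ell)\neq0$ and with $|\ell(q-p)|=|q-p|$ for every $q$ in this fibre. The polynomial $Q(\pi,\ell,y',\cdot)$ has nonconstant reduction, so it has a root in $O$. The corresponding common zero $q\in\bar S(K)$ is not at infinity, by the choice of $\pi$. It lies in the fibre and satisfies $|\ell(q-p)|\le r$. Thus $q\in\mathbb B$.

(c)⇒(a) is clear. ∎

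## 3. Sliding along a subvariety

Put $\mathcal D^\circ=\bigcup_m k[[u^{1/m},t]]$ and $\mathcal D=\mathcal D^\circ[1/u]$. A *disc* in a variety is a $\mathcal D$-valued point of it. For $f\in\mathcal D$, we write $f(0),f'(0)\in K$ for the value and the $t$-derivative at $t=0$.

Call $f\in\mathcal D$ *steady* if $f-f(0)\in f(0)\,t\,\mathcal D^\circ$. We use two facts.

- **(D1)** An element is steady if and only if it is zero or a unit. Indeed, every unit of $\mathcal D$ is a rational power of $u$ times a unit of $\mathcal D^\circ$. A steady $f$ satisfies $|f'(0)|\le|f(0)|$.
- **(D2)** Every finite étale $\mathcal D$-algebra splits. Indeed, it is defined over some $k[[u^{1/m},t]][1/u]$, and Abhyankar's lemma [SGA1, XIII, §5] splits it after a further root of $u$ is extracted.

**Lemma 3.1.** *Let $\mathcal G\subset k[z_1,\dots,z_m,v_1,\dots,v_l]$ be finite. There is a finite partition of $\mathbb A^m$ into locally closed strata with the following property. For every disc $z(t)$ in a stratum and every $v\in K^l$, there is $v(t)\in\mathcal D^l$ with $v(0)=v$ such that $g(z(t),v(t))$ is steady for all $g\in\mathcal G$.*

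*Proof.* Let $l=1$. Every irreducible subvariety of $\mathbb A^m$ has a dense open subset with a finite étale cover on which each $g$ is either zero or a unit times a product of factors $v-\phi_i$. We may arrange that the differences $\phi_i-\phi_j$, for $i\ne j$, are units. Noetherian induction gives a partition into such subsets.

By (D2), $z(t)$ lifts to the cover. This gives elements $\phi_i(t)\in\mathcal D$ with steady differences. If there are no roots $\phi_i$, take $v(t)=v$. Otherwise choose $i$ minimizing $|v-\phi_i(0)|$, and set
$$v(t)=\phi_i(t)+v-\phi_i(0).$$
For $f=v(t)-\phi_j(t)$ we have
$$f-f(0)\in(\phi_i(0)-\phi_j(0))\,t\,\mathcal D^\circ,\qquad|\phi_i(0)-\phi_j(0)|\le|f(0)|.$$
So every such $f$ is steady, and hence so is every $g(z(t),v(t))$.

For $l>1$, apply this case to the last variable, obtaining a partition of $\mathbb A^{m+l-1}$. Choose a finite set $\mathcal G'$ of polynomials whose vanishing or nonvanishing determines the stratum of a point. By (D1), and since $\mathcal D$ is reduced, a disc on which all members of $\mathcal G'$ are steady lies in one stratum. Now apply induction to $\mathcal G'$. ∎

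**Proposition 3.2.** *Let $S\subseteq\mathbb A^N$ be closed of pure dimension $d\ge1$, and let $\mathcal G\subset k[x]$ be finite. There is a closed subset $S'\subseteq S$ of dimension less than $d$ with the following property. Suppose that $p\in K^N$ and $r\in|K^\times|$ satisfy*
$$\operatorname{dist}(p,S)<r\le\operatorname{dist}(p,S').$$
*Then there is a $d$-dimensional subspace $V\subseteq K^N$ such that*
$$|\xi g|\le|g(p)|\,|\xi|/r\qquad(\xi\in V,\ g\in\mathcal G).$$

*Proof.* We may assume $S\neq\emptyset$. Apply Lemma 3.1, with base variables $z$ and fibre variables $x$, to the polynomials $g(x)$, for $g\in\mathcal G$, and $x_i-z_i$. Choose a dense open $S^\circ\subseteq S$, each of whose connected components lies in one stratum.

Take $\Pi$ from Lemma 2.1. For each $\pi\in\Pi$ choose a nonzero polynomial $\delta_\pi$ on $\mathbb A^d$ such that the part of $S$ over $\{\delta_\pi\ne0\}$ is étale over it and lies in $S^\circ$. Put
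$$S'=\bigcup_{\pi\in\Pi}S\cap\{\delta_\pi\circ\pi=0\}.$$
The projections are finite, so $\dim S'<d$.

Given $p$ and $r$, choose $q\in S(K)$ with $|p-q|<r$. Then $\operatorname{dist}(q,S')\ge r$.

For some $\pi\in\Pi$, the polynomial $\delta_\pi$ has no zero in the open ball of radius $r$ about $\pi q$. Otherwise there is $r'<r$ in $|K^\times|$ such that every $\delta_\pi$ has a zero within distance $r'$ of $\pi q$. Lemma 2.1(c) would then give a point of $S'$ within distance $r'$ of $q$, which is impossible.

Fix this $\pi$. In particular $S$ is smooth at $q$. Let $\eta\in T_qS$ with $|\eta|\le r$. The polynomial $\delta_\pi(\pi q+t\,\pi\eta)$ has no root with $|t|<1$, so it is a unit of $\mathcal D$. By (D2), the disc $\pi q+t\,\pi\eta$ lifts to a disc $z(t)$ in $S^\circ$ with $z(0)=q$. Étaleness gives $z'(0)=\eta$.

Lemma 3.1 gives $x(t)$ with $x(0)=p$ such that all $g(x(t))$ and all $x_i(t)-z_i(t)$ are steady. By (D1), the vector $\xi=x'(0)$ satisfies
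$$|\xi g|\le|g(p)|,\qquad|\xi-\eta|\le|p-q|<r.$$

Apply this to $\eta_i=\varpi e_i$, where $|\varpi|=r$ and $e_1,\dots,e_d$ is an $O$-basis of $T_qS\cap O^N$. The resulting vectors $\xi_i/\varpi$ have the same reductions as the $e_i$. Hence $|\sum a_i\xi_i|=r\max|a_i|$, and their span is the required $V$. ∎

## 4. The modification

Put $J=I\cdot\operatorname{Fitt}_n(\Omega_X)$, so that $V(J)=\Sigma$. Fix a finite affine open cover of $X$, with closed embeddings $U\subseteq\mathbb A^N$. We call these *charts*. In each chart fix a finite set $\Gamma_J\subset k[x]$ generating $J|_U$.

### The flag

We choose reduced closed subsets
$$X=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_n,$$
with $Z_j$ empty or of pure dimension $n-j$. Suppose $Z_0,\dots,Z_{j-1}$ have been chosen. In each chart let $\mathcal G_j$ consist of

- a finite set of generators of the ideal of $U$;
- the set $\Gamma_J$;
- the sets $\Gamma_a(Z_i\cap U)$, for $1\le i<j$ and $a\ge0$.

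Apply Proposition 3.2 to $Z_{j-1}\cap U$ and $\mathcal G_j$. Choose $Z_j$ to contain the resulting sets $S'$ for all charts.

### Widths and coefficient ideals

An *arc* is a morphism $p:\operatorname{Spec}O\to X$ whose generic point maps outside $\Sigma$. In a chart containing the image of its closed point, it is a point of $O^N$. For an ideal $\mathfrak a$, write $|\mathfrak a|=\max|g(p)|$, the maximum being over local generators. Define
$$\rho=|J|,\qquad w_j=\max\bigl(\rho,\ \min(1,\operatorname{dist}(p,Z_j\cap U))\bigr).$$
Then $0<\rho\le w_1\le\dots\le w_n\le1$.

The $w_j$ do not depend on the chart. Indeed, for $0<|\varpi|<1$, the inequality $|p-q|\le|\varpi|$ says that $q$ is an $O$-point agreeing with $p$ on $\operatorname{Spec}O/(\varpi)$.

In a chart, let $C_{j,a}\subseteq\mathcal O_U$ be the ideal generated by $\Gamma_a(Z_j\cap U)$. Choose $M\geq1$ divisible by every $a\ge1$ for which some $C_{j,a}$ is nonzero in some chart. Summing over the nonzero $C_{j,a}$, put
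$$A_j=\sum_{a\ge0}J^aC_{j,a},\qquad B_j=A_j^M+\sum_{a\ge1}A_j^{M-M/a}\,C_{j,a}^{M/a}.$$
Both ideals contain a power of $J$, because $\sum_aC_{j,a}=\mathcal O_U$. Write $c_{j,a}=|C_{j,a}|$ and $\alpha_j=|A_j|=\max_ac_{j,a}\rho^a$.

**Lemma 4.1.** *On every arc,*
$$\max\Bigl(1,\ \max_{a\ge1}(c_{j,a}/\alpha_j)^{1/a}\Bigr)=1/w_j.\tag{4.1}$$
*Consequently $c_{j,a}\le\alpha_jw_j^{-a}$ for all $a\ge0$, and $|B_j|=(\alpha_j/w_j)^M$.*

*Proof.* If $Z_j\cap U$ is empty, both sides are $1$.

Suppose it meets the closed ball of radius $\rho$ about $p$. Then $w_j=\rho$. By Lemma 2.1, the maximum defining $\alpha_j$ is attained at some $a\ge1$. This gives (4.1).

In the remaining case, Lemma 2.1 gives $\alpha_j=c_{j,0}$ and
$$\rho<\min_{a\ge1}(c_{j,0}/c_{j,a})^{1/a}=\operatorname{dist}(p,Z_j\cap U).$$
Again (4.1) follows. ∎

**Lemma 4.2.** *On the normalization of $X$, the integral closures of $A_j$ and of $B_j$ agree on overlaps of charts.*

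*Proof.* By the valuative criterion, it suffices to compare orders along germs of smooth curves $\gamma:(C,c)\to(X,x)$ with $x\in\Sigma$ and $\gamma(C)\not\subseteq\Sigma$. By Lemma 4.1, we need only treat $A_j$.

Put $S=Z_j\cap U$ and $d=n-j$. Let $\varpi$ generate $J\mathcal O_{C,c}$. The order of $A_j$ along $\gamma$ is
$$\operatorname{ord}_cR(\lambda,\lambda\gamma+\varpi y)\tag{4.2}$$
for general $(\lambda,y)$ with entries in $k$. By a dimension count, for general $\lambda$ the forms $\lambda(z-xz_0)$ have no common zero on $\bar S\setminus\{x\}$. So (4.2) is zero if $x\notin S$.

Suppose $x\in S$. The divisor of the Chow form is the push-forward of the incidence cycle. By the projection formula, (4.2) is therefore the intersection number at $(x,c)$ of $S\times C$ with the $d+1$ divisors defined by the components of $\lambda(z-\gamma)-\varpi y$. These components are general linear combinations of the generators of
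$$\mathfrak q=(z_1-\gamma_1,\dots,z_N-\gamma_N,\varpi)\subset\mathcal O_{S\times C,(x,c)}.$$
This ideal is primary to the maximal ideal. The general combinations generate a reduction of it, so their intersection number is the Samuel multiplicity $e(\mathfrak q)$; see [Ma, Theorems 14.13 and 14.14] and [Fu, §7.1].

Finally, $\mathfrak q$ is generated by the ideal of the graph of $\gamma$ and by $J\mathcal O_{C,c}$. It therefore does not depend on the chart. ∎

Put $P=J\prod_jA_jB_j$. By Lemma 4.2, the integral closures of these ideals glue on the normalization of $X$. Let $Y$ be the normalized blow-up of the resulting ideal.

The morphism $Y\to X$ is projective and is an isomorphism over $X\setminus\Sigma$. Over a chart, $Y$ is the normalization of $\operatorname{Bl}_P U$. Every factor of $P$ becomes invertible on $Y$. Let $E_Y$ be the preimage of $\Sigma$.

By Lemmas 4.1 and 4.2, the fractional ideals $A_j^MB_j^{-1}\mathcal O_Y$ define an effective Cartier divisor $H_j$ supported on $E_Y$. Its local equations have absolute value $w_j^M$ on arcs. Thus $w_j$ is represented by a $\mathbb Q$-ideal on $Y$. Its *rounding* is the ordinary ideal
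$$\mathfrak b_j=\mathcal O_Y(-\lceil H_j/M\rceil).$$
We have $\mathfrak b_1\subseteq\dots\subseteq\mathfrak b_n$.

## 5. A norm with singular values $1/w_j$

Fix a chart. A *marked function* is one of the following finitely many pairs $(g,\mu_g)$, where $\mu_g$ is a positive function of the arc:
$$(x_i,\,1);\qquad(g,\,\rho)\ \text{ for }g\in\Gamma_J;\qquad(g,\,\alpha_jw_j^{-a})\ \text{ for }g\in\Gamma_a(Z_j\cap U),\ 1\le j\le n.$$
In every case $|g(p)|\le\mu_g$. On the $n$-dimensional $K$-space $T_pX\subseteq K^N$, define
$$\|\xi\|=\max_{(g,\mu_g)}|\xi g|/\mu_g.$$
Note that $\|\xi\|\ge|\xi|$.

By the Smith normal form over $O$, the norms $|\cdot|$ and $\|\cdot\|$ have a common orthogonal basis. Let $s_1\ge\dots\ge s_n$ be the ratios $\|\xi\|/|\xi|$ on this basis. They satisfy the min–max formula
$$s_j=\min_{\dim V=n-j+1}\ \max_{0\ne\xi\in V}\|\xi\|/|\xi|.$$

**Proposition 5.1.** *On every arc, $s_j=1/w_j$ for all $j$.*

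*Proof. Upper bound.* By (2.2) and Lemma 4.1,
$$|\xi g|/\mu_g\le|\xi|/w_i\qquad(g\in\Gamma_a(Z_i\cap U)).\tag{5.1}$$
Also $|\xi g|\le|\xi|$ for every $g\in k[x]$. Hence $\|\xi\|\le|\xi|/\rho$ for all $\xi$. This settles the case $w_j=\rho$.

Suppose $r=w_j>\rho$. Let $l\ge1$ be the least index with $w_l=r$. Then
$$\operatorname{dist}(p,Z_{l-1}\cap U)<r\le\operatorname{dist}(p,Z_l\cap U).$$
For $l=1$, the first inequality holds because $p$ lies on $Z_0=X$.

By the choice of $Z_l$, Proposition 3.2 gives a subspace $V$ of dimension $n-l+1$ on which $|\xi g|\le|g(p)||\xi|/r$ for all $g\in\mathcal G_l$. The set $\mathcal G_l$ contains the equations of $U$, so $V\subseteq T_pX$.

For $\xi\in V$, every marked function satisfies $|\xi g|/\mu_g\le|\xi|/r$:

- for the coordinates, because $r\le1$;
- for those attached to $J$, or to $Z_i$ with $i<l$, because they lie in $\mathcal G_l$ and $|g(p)|\le\mu_g$;
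- for those attached to $Z_i$ with $i\ge l$, by (5.1) and $w_i\ge r$.

Thus $s_j\le s_l\le1/r$.

*Lower bound.* This is clear if $w_j=1$. Suppose $w_j<1$. Choose $\varpi,e\in K$ with $|\varpi|=w_j$ and $|e|=\alpha_j$. Let $R$ be the Chow form of $Z_j\cap U$. By (4.1), the polynomial
$$Q(\lambda,y)=e^{-1}R(\lambda,\lambda p+\varpi y)$$
has coefficients in $O$, and its reduction $\bar Q$ depends on $y$. Here $y$ has $n-j+1$ components.

Let $V\subseteq T_pX$ be any subspace of dimension $n-j+1$. The reduction $\bar V\subseteq k^N$ of $V\cap O^N$ has the same dimension. For general $\lambda$ over $k$, the map $\lambda:\bar V\to k^{n-j+1}$ is bijective and $\bar Q(\lambda,\cdot)$ is nonconstant. Since the characteristic is zero, there is therefore $\xi\in V$ with $|\xi|=1$ such that
$$\sum_l(\lambda\xi)_l\,\partial_{y_l}Q$$
has Gauss norm $1$ as a polynomial in $(\lambda,y)$.

The coefficients of this polynomial are $e^{-1}\varpi^{a+1}\xi g$, for $g\in\Gamma_a(Z_j\cap U)$. Hence $|\xi g|/\mu_g=1/w_j$ for some marked function. The min–max formula gives $s_j\ge1/w_j$. ∎

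**Lemma 5.2.** *For $h\in P$ and $\xi\in T_pX$, we have $|\xi h|\le|P|\,\|\xi\|$.*

*Proof.* Say that an ideal is *controlled by* $\mu$ if all its elements satisfy $|h(p)|\le\mu$ and $|\xi h|\le\mu\|\xi\|$. By the Leibniz rule and $|\xi|\le\|\xi\|$, this can be checked on generators. A product of ideals is controlled by the product of the bounds, and a sum by their maximum.

By definition, $J$ is controlled by $\rho$, and $C_{j,a}$ by $\alpha_jw_j^{-a}$. Since $\rho\le w_j$, the ideal $A_j$ is controlled by $\alpha_j$. Then $B_j$ is controlled by $(\alpha_j/w_j)^M=|B_j|$. So $P$ is controlled by $|P|$. ∎

## 6. Proof of Theorem 1.1

Fix a closed point $o\in Y$ and a chart containing its image. An *arc at $o$* is an arc whose lift to $Y$ is centered at $o$. We require its generic point to lie in a dense open set on which the finitely many rational functions under discussion are defined. Rational functions are taken on the component of $Y$ containing $o$.

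We use the following test.

**(N)** *A rational function $\varphi$ is regular at $o$ if and only if $|\varphi|\le1$ on all arcs at $o$. In that case, if $|\varphi|=1$ on one such arc, then $|\varphi|=1$ on all of them.*

Indeed, if $\varphi$ is not regular, then by normality it has a pole along a divisor through $o$. The closure of its graph then contains $(o,\infty)$. A curve through this point meeting the prescribed open set gives an arc with $|\varphi|>1$. For the second assertion, $|\varphi|=1$ is equivalent to $\varphi(o)\ne0$.

In particular, $h\in\mathfrak b_{j,o}$ if and only if $|h|\le w_j$ on all arcs at $o$.

Let $L$ be the $\mathcal O_{Y,o}$-module of rational forms generated by $dx_1,\dots,dx_N$.

**Lemma 6.1.** *The module $L$ has a basis $\theta_1,\dots,\theta_n$ such that:*

*(a) $\|\xi\|=\max_j|\theta_j(\xi)|/w_j$ on all arcs at $o$;*

*(b) $\theta_j=\sum_{a=1}^n h_{ja}\,dg_a/g_a$, for nonzero rational functions $g_a$ and elements $h_{ja}\in\mathfrak b_{j,o}$.*

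*Proof.* The ideal $\operatorname{Fitt}_n(\Omega_X)\mathcal O_{Y,o}$ is principal. It is therefore generated by one minor of order $N-n$ of the Jacobian matrix of the equations of $U$. By Cramer's rule, after renumbering, $dx_1,\dots,dx_n$ is a basis of $L$. Thus $|\xi|=\max_{b\le n}|\xi x_b|$ on arcs at $o$.

Consider the matrix $(\partial g/\partial x_b)$, with rows indexed by marked functions and columns by $b\le n$. By Proposition 5.1, on every arc at $o$,
$$\max\frac{|\text{minor of order }j|}{\text{product of the }\mu_g\text{ over its rows}}=\frac1{w_1\cdots w_j}.\tag{6.1}$$

Fix one such arc. Divide each row by an element of absolute value $\mu_g$. Perform Gaussian elimination, always choosing a pivot of largest absolute value. This selects rows $g_1,\dots,g_n$ and an ordering of the columns such that, on this arc, every leading minor
$$\Delta_j=\det(\partial g_a/\partial x_b)_{a,b\le j}$$
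attains the maximum in (6.1).

On arcs at $o$, the $M$-th powers of the $w_i$ and of the $\mu_g$ are absolute values of rational functions. The same is therefore true of the $M$-th power of
$$|\Delta_j|\,w_1\cdots w_j/(\mu_{g_1}\cdots\mu_{g_j}).$$
This quantity is at most $1$, with equality on one arc. By (N), each $\Delta_j$ attains the maximum in (6.1) on *all* arcs at $o$.

Let $\Delta_j(g,b)$ be the minor with rows $g_1,\dots,g_{j-1},g$ and columns $1,\dots,j-1,b$. Put $\Delta_0=1$ and
$$\theta_j=\sum_{b\ge j}\frac{\Delta_j(g_j,b)}{\Delta_j}\,dx_b.$$
By (6.1) and (N), the coefficients are regular at $o$. They form a unitriangular matrix, so the $\theta_j$ are a basis of $L$.

The formula for the LU decomposition gives, for every marked $g$,
$$dg=\sum_j\frac{\Delta_j(g,j)}{\Delta_{j-1}}\,\theta_j.$$
By (6.1), the $j$-th coefficient has absolute value at most $\mu_g/w_j$. Equality holds for $g=g_j$, and the coefficient vanishes for $g=g_a$ with $a<j$. After rescaling by the $\mu_g$ and $w_j$, the coefficient matrix is thus integral, and its rows $g_1,\dots,g_n$ form a triangular matrix with units on the diagonal. Hence
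$$\|\xi\|=\max_j|\theta_j(\xi)|/w_j=\max_{a\le n}|\xi g_a|/\mu_{g_a}.$$

This proves (a). It also shows that $\theta_j=\sum_af_{ja}\,dg_a$ with $|f_{ja}|\,\mu_{g_a}\le w_j$. Since $|g_a|\le\mu_{g_a}$, the function $h_{ja}=f_{ja}g_a$ lies in $\mathfrak b_{j,o}$. This proves (b). ∎

**Lemma 6.2.** *Let $\zeta$ be a rational vector field with $\|\zeta\|\le1$ on all arcs at $o$. Then $\zeta$ preserves $\mathcal O_{Y,o}$, the ideal $J\mathcal O_{Y,o}$, and every $\mathfrak b_{j,o}$.*

*Proof.* Choose generators $h_0,\dots,h_m$ of $P$ such that $h_0$ generates $P\mathcal O_{Y,o}$. By Lemma 5.2 and (N), the functions
$$\zeta x_i,\qquad\zeta(h_l/h_0),\qquad(\zeta h_0)/h_0\tag{6.2}$$
are regular at $o$.

Let $F$ be a prime divisor through $o$. If $F\not\subseteq E_Y$, the $dx_i$ generate $\Omega_Y$ at its generic point. So $\zeta$ is regular there.

Suppose $F\subseteq E_Y$. The map $Y\to\operatorname{Bl}_PU$, defined over $U$, is finite. Hence some $n-1$ of the functions $x_i$ and $h_l/h_0$ restrict to a transcendence basis of $k(F)$. Moreover, $h_0$ has positive order along $F$. In characteristic zero, the differentials of these $n-1$ functions, together with $dh_0/h_0$, form a basis of $\Omega_Y(\log F)$ at the generic point of $F$. By (6.2), $\zeta$ is regular and tangent to $F$ there.

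Since $Y$ is normal, $\zeta$ preserves $\mathcal O_{Y,o}$ and every divisorial ideal supported on $E_Y$. ∎

### The resolution

We use functorial principalization in the following form [T1, Theorem 1.1.11]. To a noetherian quasi-excellent scheme of characteristic zero and an ideal $\mathfrak c$ on it, one can assign a sequence of blow-ups centered over $V(\mathfrak c)$ and the singular locus. The resulting scheme is regular, and $\mathfrak c$ becomes the ideal of a divisor with snc support. The assignment commutes with regular morphisms.

Apply this to $Y$ and $\mathfrak c=J\mathfrak b_1\cdots\mathfrak b_n$, obtaining $W\to Y$. Since $V(\mathfrak c)=E_Y\supseteq\operatorname{Sing}Y$, the composite $\sigma:W\to X$ satisfies part 1 of the theorem. Every factor of $\mathfrak c$ becomes invertible. Define $D_j$ by
$$\mathcal O_W(-D_j)=\mathfrak b_j\mathcal O_W.$$
These divisors are supported on $E$, and $D_1\ge\dots\ge D_n\ge0$.

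**Lemma 6.3.** *Let $\operatorname{Spec}A\subseteq Y$ be open. A $k$-derivation $\zeta$ of $A$ that preserves $\mathfrak c$ lifts to a section of $T_W(-\log E)$ over $\operatorname{Spec}A$.*

*Proof.* The ring $A[[t]]$ is excellent [Va], and $A\to A[[t]]$ is regular. So the principalization of $\mathfrak cA[[t]]$ is the base change of $W$.

The $k[[t]]$-automorphism $\exp(t\zeta)$ of $A[[t]]$ preserves this ideal. By functoriality, it lifts to the base change of $W$. The lift is the identity modulo $t$, because it is so on a dense open subset of $W$. Modulo $t^2$ it therefore gives a regular vector field extending $\zeta$. This field preserves $\mathfrak c\mathcal O_W$, so it is tangent to every component of $E$. ∎

### Conclusion

Let $o'\in W$ be a closed point over $o$. Take the $\theta_j$ of Lemma 6.1, and let $\xi_1,\dots,\xi_n$ be the dual rational vector fields. Choose $b_j\in\mathfrak b_{j,o}$ generating $\mathfrak b_j\mathcal O_{W,o'}$. Put
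$$\zeta_j=b_j\xi_j,\qquad\omega_j=\theta_j/b_j.$$

By Lemma 6.1(a), $\|\zeta_j\|=|b_j|/w_j\le1$ on arcs at $o$. By Lemmas 6.2 and 6.3, $\zeta_j$ is a section of $T_W(-\log E)$ near $o'$.

Near $o'$, the form $\omega_j$ is regular off $E$, because $\theta_j$ is regular and $b_j$ is invertible there. By Lemma 6.1(b),
$$\omega_j=\sum_a\frac{h_{ja}}{b_j}\,\frac{dg_a}{g_a},$$
and the coefficients $h_{ja}/b_j$ are regular at $o'$. So $\omega_j$ is logarithmic at the generic point of each component of $E$ through $o'$. Since $\Omega_W(\log E)$ is locally free, $\omega_j$ is a section of it near $o'$.

Finally, $\omega_i(\zeta_j)=\delta_{ij}$. Hence $\omega_1,\dots,\omega_n$ is a basis of $\Omega_W(\log E)$ at $o'$. The image of $\sigma^*\Omega_X$ has the basis $\theta_j=b_j\omega_j$. This proves part 2 when $k$ is algebraically closed.

### Arbitrary ground fields

For general $k$, choose the charts and generators over $k$. At each step choose $Z_j$ over $k$, containing the images in $X$ of the sets $S'$ found over $\bar k$. The Chow forms can then be taken over $k$. Thus $Y$, the $\mathfrak b_j$, $W$ and the $D_j$ are defined over $k$, and their formation commutes with extension to $\bar k$.

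The equalities $\mathcal F_i(\sigma)=\mathcal O_W(-D_{i+1}-\dots-D_n)$ descend by faithful flatness. They imply part 2 by Gaussian elimination over the local rings of $W$. This completes the proof of Theorem 1.1. ∎

## 7. Two extensions

**Corollary 7.1.** *Let $f:X\to T$ be any morphism of integral varieties over an algebraically closed field of characteristic zero. There are a projective birational morphism $\tau:W\to X$, with $W$ smooth, and an snc divisor $E\subset W$ such that every nonzero ideal of minors of*
$$(f\tau)^*\Omega_T\to\Omega_W(\log E)$$
*is locally generated by a monomial in the components of $E$.*

*Proof.* Replacing $T$ by the closure of the image does not change these ideals, so assume $f$ is dominant. By [ADK, Theorem 1.1], there are projective birational morphisms $X'\to X$ and $T'\to T$ such that $f$ lifts to a toroidal morphism $X'\to T'$ of smooth varieties with snc boundaries. This morphism is log smooth.

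By [RG, 5.7.12], some blow-up $\operatorname{Bl}_IT$ with $I\neq0$ dominates $T'$. After multiplying $I$ by a nonzero ideal, we may assume that $V(I)$ contains the image of the boundary of $T'$. Theorem 1.1, applied to $(T,I)$, gives a pair $(T_1,E_1)$ with a morphism of log schemes $T_1\to T'$.

The fine and saturated fibre product $X'\times_{T'}T_1$ is log smooth over $T_1$, and it is projective and birational over $X'$. Let $(W,E)$ be a projective toroidal resolution of it. Then $W\to T_1$ is log smooth, so $\Omega_{T_1}(\log E_1)$ pulls back to a subbundle of $\Omega_W(\log E)$. The preimage of $E_1$ lies in $E$. Pulling back the bases of Theorem 1.1 proves the claim. ∎

**Corollary 7.2.** *The Hsiang–Pati conjecture holds for reduced complex analytic spaces of any pure dimension with isolated singularities.*

*Proof.* Each singular germ is algebraic, by [Ar, Theorem 3.8]. Apply Theorem 1.1 with $I=\mathcal O$ to an algebraic model of each germ. Near the singular points, the resulting modifications are isomorphisms away from those points. They therefore glue with the identity of the smooth locus. ∎
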